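# Saturation of scaling exponents for a scalar in Gaussian Kolmogorov turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations indicate that the scaling exponents of a passive scalar in a turbulent flow stay bounded as the order of the moment increases. We prove this for a class of Gaussian velocity fields that are correlated in time, including fields with Kolmogorov's spectrum and eddy lifetimes, in every dimension $d\ge2$. It follows that the high moments of the scalar dissipation diverge like powers of the diffusivity, although its mean is bounded.

---

A central problem in turbulent mixing is to find the size of the structure functions
$$S_p(y)=\mathbb E\,|\theta(x+y)-\theta(x)|^p$$
of a scalar $\theta$ carried by a rough incompressible flow. If the velocity has Hölder exponent $\alpha$ and the diffusivity $\kappa$ is small, one expects $S_p(y)\approx|y|^{\zeta_p}$ over a long range of scales. The dimensional argument of Obukhov [17] and Corrsin [6] gives $\zeta_p=p(1-\alpha)/2$, which is $p/3$ for Kolmogorov's value $\alpha=1/3$.

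The observed exponents are much smaller for large $p$. Celani, Lanotte, Mazzino and Vergassola [3] found numerically that they *saturate*:
$$\sup_p\zeta_p<\infty. \tag{1}$$
They attributed this to fronts formed by persistent strain, and predicted (1) for a wide class of random velocities. Three-dimensional Navier–Stokes simulations [14] give a limiting exponent near $1.2$.

Kraichnan [15] argued that anomalous scaling occurs even when the velocity is Gaussian, and Holzer and Siggia [13] observed intermittent scalars in Gaussian flows. In Kraichnan's model the velocity is white in time, so the moments of $\theta$ obey closed equations. There the exponents were computed perturbatively in [5, 11], and high orders were studied by formal instanton calculations in [2, 4]. For Gaussian velocities with a finite correlation time the equations do not close, and the predictions come from the renormalization group [1].

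Much of the rigorous work concerns the second moment: see [7, 18] for the white-in-time model and [8, 9] for a time-correlated kinematic model. Higher Sobolev norms in Kraichnan's model are studied in [21]. Hess-Childs and Rowan [12] designed a deterministic flow with an intermittent scalar. The recent paper [20] treats anomalous scaling in self-similar random flows by an argument based on a perturbative computation. We know of no earlier proof of (1) for a time-correlated Gaussian flow with Kolmogorov scaling.

We give such a proof here, with no small parameter. The picture of a rare straining flow that dominates the high moments comes from [2, 3, 4]. Our task is to show that a front can be forced at a bounded cost in probability for each octave of scales.

Let $d\ge2$ and $0<\alpha<1$, and put $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Let $u$ be a centred Gaussian field on $\mathbb R\times\mathbb T^d$ with covariance
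$$\mathbb E\,u(t,x)\otimes u(t',x')=\sum_{k\in\mathbb Z^d\setminus\{0\}}\sigma_k^2\,\rho_k(t-t')\Big(I-\frac{k\otimes k}{|k|^2}\Big)e^{ik\cdot(x-x')}. \tag{2}$$
Here $\sigma_k=\sigma_{-k}$, and $\rho_k=\rho_{-k}$ is real, continuous and positive definite, with $\rho_k(0)=1$. We assume
$$\sigma_k^2\asymp|k|^{-d-2\alpha},\qquad \mathbb E\,|u(t,x)-u(0,x)|^2\ll|t|^{2\alpha/(1-\alpha)}. \tag{3}$$
For $\alpha=1/3$ these are the $k^{-5/3}$ energy spectrum and the dimensionally matching bound $O(|t|)$ in time.

The scalar solves
$$d\theta+u\cdot\nabla\theta\,dt=\kappa\Delta\theta\,dt+\Phi\cdot dW_t,\qquad 0<\kappa\le1, \tag{4}$$
where $W$ is a Brownian motion in $\mathbb R^m$ independent of $u$. The source $\Phi:\mathbb T^d\to\mathbb R^m$ is smooth and has mean zero. We assume that $\Phi(x)\cdot\Phi(x')$ depends only on $x-x'$, and that $D\Phi(0)$ is injective. An example is $\Phi=(\cos x_i,\sin x_i)_{i\le d}$.

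We start (4) from zero at time $-T$, where $1\le T\le\infty$, and write $\theta$ for the solution at time $0$. Thus $T=\infty$ is the stationary state. Put
$$\eta=\kappa^{1/(1+\alpha)},\qquad \chi=\kappa|\nabla\theta(x)|^2.$$
The energy balance gives $\mathbb E\chi\le\frac12|\Phi(0)|^2$, with equality when $T=\infty$. Implied constants may depend on the law of $u$ and on $\Phi$. Any other dependence is shown by subscripts.

**Theorem.** *There is a finite $\gamma$, depending only on the law of $u$, and there are positive constants $L$ and $r_0$, independent of $\kappa$ and $T$, with the following property. Whenever $L\eta\le|y|\le r_0$ and $a>0$,*
$$\mathbb P\big(|\theta(x+y)-\theta(x)|\ge a\big)\gg_a|y|^\gamma. \tag{5}$$
*In particular, in this range,*
$$S_p(y)\gg|y|^\gamma\qquad\text{for all }p>0. \tag{6}$$
*Moreover, for all $q\ge1$ and all sufficiently small $\kappa$,*
$$\mathbb E\chi^q\gg_q\kappa^{\,\gamma-q\frac{1-\alpha}{1+\alpha}}. \tag{7}$$
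*When $T$ is finite the coefficient of $q$ is best possible: for every $\epsilon>0$,*
$$\mathbb E\chi^q\ll_{q,\epsilon,T}\kappa^{-\epsilon-q\frac{1-\alpha}{1+\alpha}}. \tag{8}$$

By (6), any inertial-range exponents satisfy $\zeta_p\le\gamma$. So (1) holds, and the Obukhov–Corrsin law fails for all large $p$. Since $S_2(y)\le|y|^2\,\mathbb E\chi/\kappa$, we also obtain
$$\frac{S_p(y)}{S_2(y)^{p/2}}\gg_p|y|^\gamma\Big(\frac{\sqrt\kappa}{|y|}\Big)^p.$$
In the Kolmogorov case, take $|y|=\kappa^b$ with $1/2<b<3/4$. Then for large $p$ this ratio diverges like a power of $1/\kappa$, whereas for the velocity it is bounded.

The second condition in (3) holds if $\rho_k(t)=\rho(|k|^zt)$ with $0\le z\le1-\alpha$, and $1-\rho(t)\ll|t|^\nu$ for some $\nu>2\alpha/(1-\alpha)$. To see this, split the sum over $k$ at $|k|=|t|^{-1/(1-\alpha)}$. The Theorem therefore covers:

- the Kolmogorov exponents $\alpha=1/3$, $z=2/3$ with any twice differentiable $\rho$, such as $e^{-t^2}$, $(1+|t|)e^{-|t|}$, or $\cos t$ (compare the kinematic simulations of [10]);
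- time-independent fields, for every $\alpha$;
- $\rho(t)=e^{-|t|}$, for $\alpha<1/3$ and $z\le1-\alpha$.

For $\rho(t)=e^{-|t|}$ at exactly $\alpha=1/3$, $z=2/3$, condition (3) fails by a logarithm, and we make no claim. Nor do we find the best $\gamma$, or prove that the exponents $\zeta_p$ exist as limits or are positive.

**Proof of the Theorem.** Write $y=2re$ with $|e|=1$ and $r<1/4$. The law of $\theta$ is invariant under translations, so it suffices to study $\Delta=\theta(re)-\theta(-re)$. We shall choose a linear functional $Z$ of the velocity, with variance $V\ll\log(1/r)$, and a constant $A$ depending only on the law of $u$. Put $\Lambda=\exp(AZ-A^2V/2)$ and
$$I_1=\mathbb E\big[\mathbf 1_{|\Delta|\ge a}\,\Lambda\big],\qquad I_2=\mathbb E\Lambda^2=e^{A^2V}\le r^{-CA^2}.$$
Here $C$ also depends only on the law of $u$. Our aim is the bound $I_1\gg_a r^{1+d\alpha}$. The Cauchy–Schwarz inequality then gives
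$$\mathbb P(|\Delta|\ge a)\ge\frac{I_1^2}{I_2}\gg_a r^{\,2+2d\alpha+CA^2},$$
which is (5).

We first express $\Delta$ through particle paths. Put $v(s,x)=-u(-s,x)$, a field with the same law as $u$. From (2) and (3),
$$\mathbb E|v(s,x)-v(s',x')|^2\ll\big(|x-x'|+|s-s'|^{1/(1-\alpha)}\big)^{2\alpha}. \tag{9}$$
Thus $v$ is almost surely locally Hölder continuous, and the unforced equation has classical solutions. Let $g_s$ be the value at time $0$ of the $\mathbb R^m$-valued unforced solution that equals $\Phi$ at time $-s$. Duhamel's formula and Itô's formula give
$$\theta(x)=\int_{-T}^0g_{-t}(x)\cdot dW_t,\qquad g_s(x)=\mathbb E_B\,\Phi(X_s),$$
where
$$dX_s=v(s,X_s)\,ds+\sqrt{2\kappa}\,dB_s,\qquad X_0=x. \tag{10}$$
Here $X$ is a weak solution in $\mathbb R^d$, and $\mathbb E_B$ denotes expectation with $v$ held fixed.

By stationarity, $g_s$ has the law of the unforced solution at time $s$ started from $\Phi$ at time $0$. The energy identity for that solution and the Itô isometry give the bound for $\mathbb E\chi$ stated above. Together with Poincaré's inequality, they also show that the integral defining $\theta$ converges when $T=\infty$. Given $v$, the variable $\Delta$ is a centred Gaussian with variance
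$$\int_0^T|g_s(re)-g_s(-re)|^2\,ds. \tag{11}$$

To define $Z$ we construct a flow that separates the points $\pm re$. Write $x=(x_1,x^\perp)$ for the components of $x$ along $e$ and perpendicular to $e$. Define $J$ by $2^{-J}\le r<2^{1-J}$. Choose a smooth $\varphi$ supported in $[1/4,1]$ with $\sum_{j\in\mathbb Z}\varphi(2^jt)=1$ for $t>0$. Choose a smooth $\psi$ equal to $1$ on $[0,3/2]$ and to $0$ on $[2,\infty)$. Set
$$F(x)=\operatorname{sgn}(x_1)\,|x_1|^\alpha\,\psi\Big(\frac{|x^\perp|}{|x_1|}\Big)\sum_{j=0}^J\varphi(2^j|x_1|),\qquad w=\big(\operatorname{div}_{x^\perp}(Fx^\perp),\,-x^\perp\partial_1F\big).$$
The field $w$ is smooth, odd and divergence free. It is supported in $|x|\le\sqrt5<\pi$, so we may regard it as a field on $\mathbb T^d$. Also
$$w(x)=\big((d-1)x_1^\alpha,\,-\alpha x_1^{\alpha-1}x^\perp\big)\qquad\text{if }|x^\perp|\le x_1\text{ and }r/2\le x_1\le1/4. \tag{12}$$

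We have $w(x)=\sum_{j=0}^J2^{-j\alpha}w_0(2^jx)$, where $w_0$ is a rotation of a fixed smooth field of compact support. Hence for $k\ne0$, uniformly in $r$ and $e$, the Fourier coefficients satisfy
$$|\hat w(k)|\ll\sum_{j=0}^J2^{-j(d+\alpha)}(1+2^{-j}|k|)^{-d-2}\ll\frac{|k|^{-d-\alpha}}{1+r|k|}. \tag{13}$$
Now take
$$Z=\sum_{k\ne0}\sigma_k^{-2}\,\hat w(k)\cdot\overline{\hat v(0,k)}.$$
This is a real Gaussian variable, and by (3) and (13) its variance is
$$V=\sum_{k\ne0}\frac{|\hat w(k)|^2}{\sigma_k^2}\ll\sum_{k\ne0}\frac{|k|^{-d}}{(1+r|k|)^2}\ll\log(1/r).$$

By the Cameron–Martin formula, the law of $v$ under $\Lambda\,d\mathbb P$ is the law of $v+Ah$ under $\mathbb P$, where
$$h(s,x)=\mathbb E[Z\,v(s,x)]=\sum_{k\ne0}\rho_k(s)\,\hat w(k)\,e^{ik\cdot x}.$$
The last equality uses $k\cdot\hat w(k)=0$. Since $\hat w(0)=0$, we have $h(0,\cdot)=w$.

We need to know that $h$ stays close to $w$. Let $0<s\le1$ and $\mu=s^{1/(1-\alpha)}$. Since $0\le1-\rho_k\le2$, the bounds (13) and (3) give
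$$|h(s,x)-w(x)|\ll\sum_{|k|>1/\mu}|k|^{-d-\alpha}+\mu^{-\alpha}\sum_{0<|k|\le1/\mu}\sigma_k^2\big(1-\rho_k(s)\big)\ll\mu^\alpha.$$
Similarly, $|w(x)-w(x')|\ll\sum_k|k|^{-d-\alpha}\min(1,|k||x-x'|)\ll|x-x'|^\alpha$. So there is a constant $C_0$, depending only on the law of $u$, such that
$$|h(s,x)-w(x)|\le C_0\,s^{\alpha/(1-\alpha)},\qquad|w(x)-w(x')|\le C_0|x-x'|^\alpha. \tag{14}$$

Next we control the fluctuations about $Ah$. Let
$$Q_j=\{(s,x):0\le s\le2^{-j(1-\alpha)},\ |x|\le2^{-j}\}.$$
The rescaled fields $2^{j\alpha}\big(v(2^{-j(1-\alpha)}s,2^{-j}x)-v(0,0)\big)$ satisfy (9) on $Q_0$, uniformly in $j$. By Dudley's entropy bound their suprema have bounded means. Thus, for a suitable $C_1$, each of the events
$$\sup_{Q_j}|v-v(0,0)|\le C_12^{-j\alpha}\qquad(0\le j\le J)$$
has probability at least $1/2$. The event $|v(0,0)|\le r^\alpha$ has probability $\gg r^{d\alpha}$.

Royen's Gaussian correlation inequality [19] (see also [16]) says that $\mathbb P(E\cap E')\ge\mathbb P(E)\mathbb P(E')$ for a centred Gaussian measure on $\mathbb R^n$ and closed convex symmetric sets $E,E'$. We apply it to the values of $v$ at finitely many points, and let the points become dense. It follows that the $J+2$ events above occur together with probability $\gg2^{-J}r^{d\alpha}$.

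Let $K$ be the set of continuous fields $f$ such that
$$|f(s,x)|\le C_2\max\big(r,|x|,s^{1/(1-\alpha)}\big)^\alpha\quad\text{on }Q_0, \tag{15}$$
where $C_2=1+2C_1$. If all the events occur then $v\in K$: choose $j\le J$ so that the maximum in (15) lies in $(2^{-j-1},2^{-j}]$, and note that $(s,x)\in Q_j$. Therefore
$$\mathbb E\big[\mathbf 1_{v-Ah\in K}\,\Lambda\big]=\mathbb P(v\in K)\gg r^{1+d\alpha}. \tag{16}$$

It remains to bound (11) from below when $v-Ah\in K$. Put $\lambda=(1-\alpha)A/2$. Fix $\delta\in(0,1/4]$ small and $A$ large, so that $\lambda\ge1$ and
$$\frac{C_2}{A}+C_0\lambda^{-\alpha/(1-\alpha)}+C_0\delta^\alpha\le\frac18. \tag{17}$$
These choices depend only on the law of $u$. Define
$$R(s)=(r^{1-\alpha}+\lambda s)^{1/(1-\alpha)},$$
and let $G$ be the event that $\sqrt{2\kappa}\,|B_s|\le\delta R(s)$ for all $s\ge0$. Since $R(r^{1-\alpha}t)\ge r(1+t)$, Brownian scaling gives
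$$\mathbb P_B(G)\ge\mathbb P_B\Big(\sup_{t\ge0}\frac{|B_t|}{1+t}\le\frac{\delta}{\sqrt2}\Big(\frac r\eta\Big)^{(1+\alpha)/2}\Big). \tag{18}$$
The supremum is almost surely finite, so the right side tends to $1$ as $r/\eta\to\infty$.

Suppose that $v-Ah\in K$ and that $G$ occurs. Let $X$ solve (10) from $re$, and put $Y=X-\sqrt{2\kappa}\,B$, so that $\dot Y=v(s,X)$. Let $\tau$ be the first time at which one of the inequalities
$$|Y^\perp|<Y_1,\qquad R/2<Y_1<1/4$$
fails. For $s\le\tau$ we have
$$r\le2Y_1,\qquad s^{1/(1-\alpha)}\le2\lambda^{-1/(1-\alpha)}Y_1,\qquad|X-Y|\le2\delta Y_1,\qquad|X|\le2Y_1.$$
In particular $(s,X)\in Q_0$. Then (14), (15) and (17) give
$$\begin{aligned}|\dot Y-Aw(Y)|&\le|v(s,X)-Ah(s,X)|+A|h(s,X)-w(X)|+A|w(X)-w(Y)|\\&\le(2Y_1)^\alpha\big(C_2+AC_0\lambda^{-\alpha/(1-\alpha)}+AC_0\delta^\alpha\big)\le\tfrac14AY_1^\alpha.\end{aligned}$$
Combining this with (12), we find that for almost all $s\le\tau$
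$$\tfrac34AY_1^\alpha\le\dot Y_1\le dAY_1^\alpha,\qquad\frac{d}{ds}|Y^\perp|\le\tfrac14AY_1^\alpha\le\tfrac13\dot Y_1.$$
Put $H=(2d)^{1/(1-\alpha)}$. Integration yields
$$R(s)\le Y_1\le HR(s),\qquad|Y^\perp|\le Y_1/3\qquad(s\le\tau).$$
So the only inequality that can fail at time $\tau$ is $Y_1<1/4$, and hence $R(\tau)\ge1/(4H)$.

Let $\ell<1/(8H)$ be a small constant, and suppose that $r\le\ell$. The interval $\mathcal I=\{s\ge0:\ell\le R(s)\le2\ell\}$ lies in $[0,1]$ and ends before $\tau$. Its length is $(2^{1-\alpha}-1)\ell^{1-\alpha}/\lambda$. For $s\in\mathcal I$ we have shown that, on $G$,
$$e\cdot X_s\ge\tfrac34\ell,\qquad|X_s|\le4H\ell.$$
Since $w$ is odd, the same argument applies to $-X$ when $X$ starts from $-re$.

By (18) we may choose $L$, depending on $\ell$, so that $\mathbb P_B(G)\ge1-\ell^2$ whenever $2r\ge L\eta$. Let $m_\pm=\mathbb E_B[X_s\mathbf 1_G]$ for the path started at $\pm re$. For $s\in\mathcal I$, Taylor's formula gives
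$$g_s(\pm re)=\Phi(0)+D\Phi(0)\,m_\pm+O(\ell^2),\qquad\pm\,e\cdot m_\pm\ge\ell/2.$$
Thus $|m_+-m_-|\ge\ell$. As $D\Phi(0)$ is injective, we can fix $\ell$ so small that $|g_s(re)-g_s(-re)|\gg\ell$ throughout $\mathcal I$. We take $r_0=2\ell$.

The variance (11) is now $\gg1$ whenever $v-Ah\in K$. On this event, therefore, $\mathbb P(|\Delta|\ge a\mid v)\gg_a1$. By (16) we obtain $I_1\gg_a r^{1+d\alpha}$, and (5) follows. Taking $a=1$ gives (6).

For (7), take $|y|=L\eta$, which is allowed once $\kappa$ is small. By translation invariance and Jensen's inequality,
$$\mathbb E\chi^q\ge\kappa^q|y|^{-2q}S_{2q}(y)\gg_q\kappa^q\eta^{\gamma-2q}\ge\kappa^{\,\gamma-q\frac{1-\alpha}{1+\alpha}}.$$

Finally we prove (8). Let $T<\infty$ and $0<\beta<\alpha$, and put
$$M=1+\sup_{-T\le t\le0}\ \sup_{x\ne x'}\frac{|u(t,x)-u(t,x')|}{|x-x'|^\beta}.$$
By (9), Dudley's modulus of continuity and Fernique's theorem, all moments of $M$ are finite. Let $\vartheta$ be the unforced solution on $[-s,0]$ with $\vartheta(-s)=\Phi$, where $s\le T$. Then $\|\vartheta\|_\infty\le\|\Phi\|_\infty$, and $N=\sup|\nabla\vartheta|$ is finite by Schauder theory.

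Given $(t,x)$, choose an integral curve $\xi$ of $u$ with $\xi(t)=x$. The function $(t',z)\mapsto\vartheta(t',\xi(t')+z)$ solves the heat equation on $\mathbb R^d$, with diffusivity $\kappa$ and a source bounded by $MN|z|^\beta$. The corresponding heat kernel $\Gamma_t$ satisfies
$$\int|\nabla\Gamma_t(z)|\,|z|^\beta\,dz\ll(\kappa t)^{(\beta-1)/2}.$$
For $b>0$, apply Duhamel's formula over a time $b^2/\kappa$ before $t$, or back to $-s$ if that is shorter. This gives
$$|\nabla\vartheta(t,x)|\le\|D\Phi\|_\infty+\frac{C_3\|\Phi\|_\infty}{b}+\frac{C_3MN\,b^{1+\beta}}{\kappa}.$$
Choose $b^{1+\beta}=\kappa/(2C_3M)$ and take the supremum over $(t,x)$. We get $N\ll(M/\kappa)^{1/(1+\beta)}$, and so the same bound holds for $\|\nabla g_s\|_\infty$.

Given $u$, the vector $\nabla\theta(x)$ is a centred Gaussian. Hence
$$\mathbb E\chi^q\ll_q\kappa^q\,\mathbb E\Big(\int_0^T\|\nabla g_s\|_\infty^2\,ds\Big)^q\ll_{q,\beta,T}\kappa^{-q\frac{1-\beta}{1+\beta}}.$$
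Taking $\beta$ close to $\alpha$ gives (8). ∎
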